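\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\dd}{\mathfrak d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\ }

\title[Collapse for Vlasov-Poisson-Fokker-Planck]{On critical mass and gravitational collapse for the attractive Vlasov-Poisson-Fokker-Planck system with exterior confining potential}
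\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long time behaviour of the attractive Vlasov-Poisson-Fokker-Planck system in a star-shaped confining potential, for every mass and for data of arbitrary size, without symmetry. In dimension $d=2$, solutions of mass $\chi<8\pi$ relax to the set of equilibria. If $\chi\geq8\pi$, every solution collapses entirely to a point in infinite time. After rescaling, it converges in relative entropy to a universal profile, the product of the Liouville bubble and of a Maxwellian whose temperature is $\chi/8\pi$ times that of the bath. Its radius is equivalent to a multiple of $e^{-(1-8\pi/\chi)t}$ if $\chi>8\pi$, and is $t^{-1/2+o(1)}$ if $\chi=8\pi$. In dimension $d=3$, a solution either relaxes or concentrates a fixed amount of mass at the exact scale $e^{-2t}$. Collapse occurs for some data at every mass, and for all data at large mass. The proofs rely on new Lyapunov functionals, which replace the free energy when it is unbounded from below.
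\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Presentation of the equation}

This paper concerns a self-gravitating gas in contact with a heat bath, in dimension $d\in\{2,3\}$. Its probability density $f(t,x,v)$ solves the attractive Vlasov-Poisson-Fokker-Planck (VPFP) system
\begin{equation}\label{vpfp}
\left\{
\begin{aligned}
&\partial_tf+v\cdot\nabla_xf-\nabla_x(V+U)\cdot\nabla_vf=\nabla_v\cdot(\nabla_vf+vf),\\
&U=\chi\,\Gamma\star\rho,\qquad \rho=\int f\,dv,\qquad f(0)=f_0,
\end{aligned}
\right.
\end{equation}
on $[0,\infty)\times\R^d\times\R^d$. Here $\Gamma(x)=\frac1{2\pi}\log|x|$ if $d=2$, and $\Gamma(x)=-\frac1{4\pi|x|}$ if $d=3$. The constant $\chi>0$ is the total mass, and $V$ is a given exterior potential. The units are such that the friction and the temperature of the bath equal $1$.

For $V=0$, global solutions were constructed by Degond \cite{Deg}, Victory and O'Dwyer \cite{VO} and Bouchut \cite{Bou}. The long time behaviour was studied through the free energy by Bouchut and Dolbeault \cite{BD} and Dolbeault \cite{Dol}. H\'erau and Thomann \cite{HT} proved exponential convergence in a confining potential when the coupling is small, with a threshold depending on the datum. They left aside the attractive case in the plane, and raised the question of its trend to equilibrium. For large repulsive coupling, exponential decay was obtained for the linearised system in \cite{ADLT}, and near equilibrium by Gervais and Herda \cite{GH}, whose stability criteria require the attractive part of the interaction to be small.

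Strong attraction is of a different nature. The free energy is unbounded from below when $d=2$ and $\chi>8\pi$, and for every $\chi$ when $d=3$. Since the work of Lynden-Bell and Wood \cite{LW} on the gravothermal catastrophe, such systems are expected to collapse. For \eqref{vpfp}, the virial identities and the critical temperature were discussed by Chavanis and Sire \cite{CS}. Rigorous descriptions of collapse are available for the overdamped model, which is the Keller-Segel equation. In the plane, its solutions with finite variance are global below the mass $8\pi$ and blow up in finite time above it \cite{BDP}. At the mass $8\pi$ they concentrate in infinite time \cite{BCM}, according to a universal law recently determined by Buseghin and Collot \cite{BC}. At the kinetic level, virial arguments give finite time singularities for more singular forces \cite{CJ} or other collision operators \cite{JK}. They cannot do so for \eqref{vpfp}, whose solutions are global. To our knowledge, the asymptotic behaviour of these global solutions was not known in the strongly attractive regime.

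We work under two assumptions.

\begin{assumption}\label{A1}
The potential $V$ is $C^2$, its Hessian is bounded, $V(0)=0$, and there is $c_0>0$ such that $x\cdot\nabla V(x)\geq c_0|x|^2$ for all $x$.
\end{assumption}

In particular $|\nabla V|\leq C|x|$ and $c_0|x|^2/2\leq V\leq C|x|^2$. Any uniformly convex potential with bounded Hessian is an example, after normalising its minimum. Neither convexity nor symmetry is required.

\begin{assumption}\label{A2}
The datum $f_0$ is a bounded probability density with finite moments of all orders in $(x,v)$.
\end{assumption}

A \emph{solution} is a curve of probability densities $f\in C([0,\infty);L^1)$ which solves \eqref{vpfp} in the sense of distributions and is such that, on every bounded time interval, $f$ and each of its moments are bounded and $\nabla_vf\in L^2_{t,x,v}$. Solutions exist for all $\chi$ (Proposition \ref{exist}), and our results apply to each of them.

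We denote the Maxwellian of temperature $\theta$ and the Liouville bubbles of $\R^2$ by
\[
M_\theta(v)=\frac{e^{-|v|^2/2\theta}}{(2\pi\theta)^{d/2}},\qquad
Q(x)=\frac1{\pi(1+|x|^2)^2},\qquad Q_{\lambda,\xi}(x)=\frac1{\lambda^2}Q\Big(\frac{x-\xi}\lambda\Big),
\]
and the relative entropy by $H(f|g)=\int f\log(f/g)$. An \emph{equilibrium} is a function $\rho_*(x)M_1(v)$, where $\rho_*$ is a probability density with finite second moment which solves the Poisson-Emden equation
\[
\rho_*=\frac{e^{-V-\chi\Gamma\star\rho_*}}{\int e^{-V-\chi\Gamma\star\rho_*}dx}.
\]
We say that $f$ \emph{relaxes} if every sequence $t_n\to\infty$ has a subsequence along which $f(t_n)$ converges in $L^1$ to an equilibrium.

\subsection{Main results}

\begin{theo}\label{thm1}
Let $d=2$, let Assumptions \ref{A1} and \ref{A2} hold, and let $f$ be a solution.
\begin{enumerate}
\item[(i)] If $\chi<8\pi$, then $f$ relaxes.
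\item[(ii)] If $\chi\geq8\pi$, set $\theta=\chi/8\pi$. Then, as $t\to\infty$,
\[
\iint|x|^2f(t)\,dxdv\to0,\qquad \frac12\iint|v|^2f(t)\,dxdv\to\theta,
\]
and there exist $\lambda(t)\to0$ and $\xi(t)\to0$ such that
\begin{equation}\label{profile}
H\big(f(t)\,\big|\,Q_{\lambda(t),\xi(t)}M_\theta\big)\longrightarrow0 .
\end{equation}
\item[(iii)] If $\chi>8\pi$, there is $\lambda_\infty\in(0,\infty)$ such that
\[
\lambda(t)\sim\lambda_\infty\,e^{-(1-8\pi/\chi)t}.
\]
\item[(iv)] If $\chi=8\pi$, then $t^{1/2}\lambda(t)\to0$, and $t^{1/2+\eps}\lambda(t)\to\infty$ for every $\eps>0$.
\end{enumerate}
\end{theo}

By Pinsker's inequality, \eqref{profile} implies convergence in $L^1$. For $V=|x|^2/2$ and $\chi<8\pi$, the equilibria are the self-similar profiles of the Keller-Segel equation, for which uniqueness is known (see \cite{BDP,BKLN}). In that case (i) gives the convergence of $f(t)$.

The supercritical picture differs from the overdamped one. At the temperature of the bath, a bubble carries exactly the mass $8\pi$. With inertia, the contraction heats the gas up to the temperature at which its \emph{total} mass is critical, and all of it falls into a single bubble.

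In dimension $3$ the behaviour is decided by the sign of
\begin{equation}\label{defA}
\A(f)=\iint\Big(\frac{|v+2x|^2}2+|x|^2+V+\frac U2\Big)f\,dxdv+\frac32 .
\end{equation}

\begin{theo}\label{thm2}
Let $d=3$ and $\chi>0$, let Assumptions \ref{A1} and \ref{A2} hold, and let $f$ be a solution.
\begin{enumerate}
\item[(i)] If $\A(f(t))>0$ for all $t\geq0$, then $f$ relaxes.
\item[(ii)] Otherwise $f$ collapses. More precisely, there are $c,C>0$ such that for all large $t$
\[
ce^{2t}\leq\iint|v|^2f\,dxdv\leq Ce^{2t},\qquad ce^{2t}\leq-\int U\rho\,dx\leq Ce^{2t},
\]
\[
\sup_{\xi}\int_{|x-\xi|<Ce^{-2t}}\rho\,dx\geq c,\qquad
\sup_{\xi}\int_{|x-\xi|<re^{-2t}}\rho\,dx\leq Cr^{6/5}\quad\text{for all }r>0 .
\]
\item[(iii)] If $\chi>16\pi\sqrt{2/c_0}$, every solution collapses.
\end{enumerate}
\end{theo}

For any $\chi>0$, smooth compactly supported data which are concentrated enough in $x$ satisfy $\A(f_0)<0$. Hence, in the attractive case, the smallness threshold of \cite{HT} has to depend on the datum.

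We do not obtain a rate of convergence in the relaxing cases. In dimension $3$, we do not claim that the limiting equilibria are bounded, nor that the whole mass collapses.

The proof of Theorem \ref{thm1} starts from an exact identity (Proposition \ref{lyap}). The free energy \emph{at the temperature $\chi/8\pi$}, corrected by a virial term, is nonincreasing. It is bounded from below by the sharp logarithmic Hardy-Littlewood-Sobolev (HLS) inequality. The main task is to show that it tends to its infimum. Compactness is not enough for this, since a vanishing amount of mass located at very different scales can carry a finite free energy. We bound this stray mass linearly by the dissipation. At time $t$ there are only $O(t)$ relevant dyadic scales, while the dissipation, being integrable, is $o(1/t)$ at suitable times. This is just enough to conclude.

\subsection{Notations and plan of the paper}

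The letters $c,C$ stand for positive constants which may depend on $V$, $\chi$ and the solution. They are independent of time, except in Proposition \ref{exist}. Densities are identified with measures, and $B_r=B(0,r)$. We set $j=\int vf\,dv$ and
\begin{gather*}
K=\frac12\iint|v|^2f,\qquad P=\int V\rho,\qquad W=\frac12\int U\rho,\qquad S=\iint f\log f,\\
I=\int|x|^2\rho,\qquad Y=\int x\cdot\nabla V\,\rho,\qquad G=\int x\cdot j+\frac I2 .
\end{gather*}
The energy is $E=K+P+W$ and the free energy is $\F=E+S$. By Assumption \ref{A1}, $P$ and $Y$ are comparable to $I$.

Section \ref{s2} contains the existence result and the balance laws. Section \ref{s3} collects compactness tools and functional inequalities. Theorem \ref{thm1} is proved in Section \ref{s4}, and Theorem \ref{thm2} in Section \ref{s5}.

\section{A priori estimates}\label{s2}

\subsection{Global solutions}

Recall the interpolation inequality
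\begin{equation}\label{interp}
\int\rho^{1+k/d}dx\leq C_k\|f\|_\infty^{k/d}\iint|v|^kf .
\end{equation}
If $d=2$, it gives $-W\leq C\|\rho\|_2\leq C\|f\|_\infty^{1/2}K^{1/2}$. If $d=3$, together with the HLS and H\"older inequalities, it gives
\begin{equation}\label{W3}
|W|\leq C\|\rho\|_{6/5}^2\leq C\Big(\int\rho^{5/3}\Big)^{1/2}\leq C\|f\|_\infty^{1/3}K^{1/2}.
\end{equation}

The next result is classical when $V=0$. We include the argument, which is that of Lions and Perthame \cite{LP}, in order to cover the exterior potential.

\begin{prop}\label{exist}
Under Assumptions \ref{A1} and \ref{A2}, the system \eqref{vpfp} has a solution.
\end{prop}

\begin{proof}
Mollify $\Gamma$ with an even kernel. The forces are then Lipschitz, and the associated McKean-Vlasov stochastic equation has a global solution. We prove bounds on $[0,T]$ which do not depend on the mollification. We have $\|f(t)\|_\infty\leq e^{dt}\|f_0\|_\infty$, and the $L^2$ estimate bounds $\nabla_vf$. Since $E'=d-2K$, the above bounds on $W$ show that $K+I\leq C$. Let
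\[
m_k(t)=\sup_{s\leq t}\iint(1+|x|^k+|v|^k)f(s).
\]
Fix $k>6$ and $q=k+d$. H\"older's inequality and interpolation of velocity moments give
\begin{equation}\label{mom}
m_k(t)\leq C+C\int_0^t\big(m_k+\|\nabla U\|_q\,m_k^{1-1/q}\big)ds .
\end{equation}
If $d=2$, then $\rho$ is bounded in $L^1\cap L^2$, so $\|\nabla U\|_q\leq C$ and $m_k$ is bounded.

Let $d=3$. By \eqref{interp}, $\|\nabla U\|_\infty\leq Cm_k^C$, and hence every moment is bounded by a power of $m_k$. Let $Z_s=(X_s,\dot X_s)$ be the random flow of the Langevin equation in the potential $V$ alone, and let $\widetilde X_s$ be the position component of $Z_s^{-1}$. The Jacobian of $Z_s$ is $e^{-3s}$. Uniformly in the Brownian path,
\[
\partial_vX_s=s(\mathrm{Id}+O(s)),\qquad\partial_v\widetilde X_s=-s(\mathrm{Id}+O(s)).
\]
Thus there is $\tau>0$, depending only on $V$, such that for $s\leq\tau$ the map $v\mapsto\widetilde X_s(x,v)$ is a diffeomorphism with Jacobian comparable to $s^3$. For $t\leq\tau$, Duhamel's formula and an integration by parts in $v$ give
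\[
\rho(t)=\rho^{\rm lin}(t)+\dv\int_0^t\sigma_s\,ds,\qquad
|\sigma_s(x)|\leq Cs\,\mathbb E\int(|\nabla U|f)\big(t-s,Z_s^{-1}(x,v)\big)dv,
\]
where the density $\rho^{\rm lin}$ of the linear solution is bounded in every $L^p$, $p<\infty$. Put $\varrho_s(x)=\int f(t-s,Z_s^{-1}(x,v))dv$. By \eqref{interp} and the linear growth of the flow, $\mathbb E\int\varrho_s^{1+l/3}\leq C_lm_l(t)$ for all $l\geq2$. Since $\nabla U$ is bounded in weak $L^{3/2}$, the integral in $v$ in the bound for $\sigma_s$ is at most
\[
\min\big(Cs^{-2}\varrho_s^{1/3},\ \|\nabla U\|_\infty\varrho_s\big).
\]
Hence $\|\sigma_s\|_q\leq C\min(s^{-1}m_k^{1/q},m_k^C)$, and the Calder\'on-Zygmund inequality yields
\[
\|\nabla U(t)\|_q\leq Cm_k^{1/q}\log(2+m_k).
\]
By \eqref{mom}, $m_k$ is bounded on $[0,\tau]$, and so are all moments. We repeat the argument on successive intervals of length $\tau$.

In both dimensions the densities are bounded in every $L^p$, $p<\infty$, and weakly equicontinuous in time. The fields therefore converge locally uniformly along a subsequence, and we can pass to the limit. Continuity in $L^1$ follows from the regularisation argument recalled below.
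\end{proof}

\subsection{Balance laws}

Let $f$ be any solution. By \eqref{interp}, locally in time, $\nabla U$ is bounded and $\nabla^2U$ is bounded in $L^p$ for $1<p<\infty$. We may thus regularise in $(x,v)$ and use the commutator lemma of DiPerna and Lions \cite{DL}. With $F=-\nabla(V+U)$, this gives for $\beta\in C^2([0,\infty))$
\begin{equation}\label{renorm}
(\partial_t+v\cdot\nabla_x+F\cdot\nabla_v)\beta(f)=\Delta_v\beta(f)+v\cdot\nabla_v\beta(f)+d\,f\beta'(f)-\beta''(f)|\nabla_vf|^2 .
\end{equation}
In particular $\|f(t)\|_\infty\leq e^{dt}\|f_0\|_\infty$. Taking $\beta(s)=(s+\eps)\log(s+\eps)-\eps\log\eps$ and letting $\eps\to0$ gives the first identity below. The others follow by taking moments of \eqref{vpfp}:
\begin{equation}\label{laws}
S'=d-\iint\frac{|\nabla_vf|^2}f,\qquad E'=d-2K,\qquad I'=2\int x\cdot j,
\end{equation}
\begin{equation}\label{virial}
G'=\frac{I''+I'}2=
\begin{cases}2K-Y-\chi/4\pi&\text{if }d=2,\\ 2K-Y+W&\text{if }d=3.\end{cases}
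\end{equation}
Similarly, $\partial_t\rho+\dv j=0$, and for every Lipschitz vector field $\varphi(x)$,
\begin{equation}\label{momentum}
\Big(\frac d{dt}+1\Big)\int\varphi\cdot j=\iint\nabla\varphi:v\otimes v\,f-\int\varphi\cdot\nabla(V+U)\,\rho .
\end{equation}

\subsection{Estimates in terms of the dissipation}

Fix a temperature $\theta\geq1$. It will be $\chi/8\pi$ when $d=2$ and $\chi\geq8\pi$, and $1$ in all other cases. Write $M=M_\theta$, $w=\nabla_v\log f+v/\theta$, and
\[
\dd=\int f|w|^2dv,\qquad D=\int\dd\,dx,\qquad h=H(f|\rho M),\qquad \Pi=\int v\otimes v\,f\,dv-\theta\rho\,\mathrm{Id}.
\]
If $\theta=1$, then \eqref{laws} gives $\F'=-D$.

We have $j=\theta\int fw\,dv$ and $\Pi=\theta\int v\otimes w\,f\,dv$. The Cauchy-Schwarz inequality, applied first to $\tr\Pi$, gives
\begin{equation}\label{local}
\int\Big(|v|^2f+\frac{|\nabla_vf|^2}f\Big)dv\leq C(\rho+\dd),\qquad |j|\leq\theta\sqrt{\rho\,\dd},\qquad|\Pi|\leq C(\sqrt{\rho\,\dd}+\dd).
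\end{equation}
In particular the Wasserstein distance $\mathcal W_1$ satisfies
\begin{equation}\label{W1}
\mathcal W_1(\rho(s),\rho(t))\leq\theta\int_s^t\sqrt D .
\end{equation}
The Gaussian logarithmic Sobolev inequality and elementary entropy inequalities give
\begin{equation}\label{lsi}
\iint\big(\sqrt f-\sqrt{\rho M}\big)^2\leq h\leq\frac\theta2D,\qquad\int\frac{|j|^2}{\rho}\leq2\theta h .
\end{equation}
Finally, Talagrand's inequality for the velocity marginal gives
\begin{equation}\label{tal}
\big|\sqrt{2K}-\sqrt{d\theta}\big|^2\leq2\theta h .
\end{equation}

\section{Intermediate results}\label{s3}

\subsection{Velocity averages near local equilibrium}

In this subsection $g$ is a probability density obtained from a solution by a translation and a dilation in $(t,x)$. It solves on $[0,1]\times\R^{2d}$ an equation
\begin{equation}\label{eqg}
\partial_tg+v\cdot\nabla_xg+F(t,x)\cdot\nabla_vg=\nu\nabla_v\cdot(\nabla_vg+vg),\qquad0<\nu\leq1,
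\end{equation}
and satisfies \eqref{renorm} with the right-hand side multiplied by $\nu$. The symbols $\rho,w,D$ refer here to $g$.

Let $\B$ be the set of $\beta\in C^2([0,\infty))$ such that $\beta$, $(1+s)\beta'$ and $s\beta''$ are bounded. Fix a radial $\zeta\in C_c^\infty(B_2)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B_1$. For $\beta\in\B$ define
\[
u=\frac1d\int\zeta|v|^2\beta(g)\,dv,\qquad p_\beta(a)=\frac1d\int\zeta|v|^2\beta(aM)\,dv .
\]
The following observation plays the role of an averaging lemma \cite{GLPS}.

\begin{lemm}\label{ell}
We have $\nabla_{t,x}u=\Dv_{t,x}\RR+\sigma$, where the matrix $\RR$ and the vector $\sigma$ satisfy
\begin{gather*}
|\RR|^2+|u-p_\beta(\rho)|^2\leq C\int_{B_2}|\beta(g)-\beta(\rho M)|^2dv,\\
|\sigma|\leq C\int_{B_2}\Big((1+|F|)|\beta(g)|+g|\beta'(g)|+|\beta''(g)||\nabla_vg|^2\Big)dv,
\end{gather*}
with $C$ independent of $\beta$. If $u,\RR,\sigma$ are extended by zero for $t\notin[0,1]$, the identity holds up to measures carried by $t=0$ and $t=1$, whose densities are at most $C\int_{B_2}|\beta(g)|dv$.
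\end{lemm}

\begin{proof}
Let $r=\beta(g)-\beta(\rho M)$. Integrate the renormalised equation against $\zeta|v|^2/d$ and against $\zeta v$. Since $\beta(\rho M)$ is radial in $v$, we get
\begin{align*}
\partial_tu&=-\dv_x\int\zeta\frac{|v|^2}dv\,r\,dv+\sigma_0,\\
\nabla_xu&=-\partial_t\int\zeta v\,r\,dv-\dv_x\int\zeta\Big(v\otimes v-\frac{|v|^2}d\mathrm{Id}\Big)r\,dv+\sigma' .
\end{align*}
Here $\sigma=(\sigma_0,\sigma')$ collects the force and collision terms, with the $v$-derivatives of $\beta(g)$ moved onto the test function. The last assertion holds because $\int\zeta v\,r\,dv=\int\zeta v\beta(g)dv$.
\end{proof}

\begin{lemm}\label{comp}
Let $g_n$ solve \eqref{eqg} with coefficients $F_n,\nu_n$. Assume that $\int_0^1D_n\to0$, that $F_n\to F(x)$ in $L^1_{\rm loc}([0,1]\times\R^d)$, and that either $\theta=1$ or $\nu_n\to0$. Then there is $\rho_*\in L^1(\R^d)$ such that, along a subsequence,
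\[
\rho_n(t,x)\to\rho_*(x)\quad\text{and}\quad g_n(0,x,v)\to\rho_*(x)M(v)\qquad\text{almost everywhere.}
\]
Moreover, either $\rho_*=0$, or $\log\rho_*\in W^{1,1}_{\rm loc}$ and $\theta\nabla\log\rho_*=F$.
\end{lemm}

\begin{proof}
Apply Lemma \ref{ell} with $\beta_0(s)=s/(1+s)$. As $s\mapsto\beta_0(s^2)$ is Lipschitz, \eqref{lsi} shows that $\RR_n$ and $u_n-p_{\beta_0}(\rho_n)$ tend to $0$ in $L^2$. By \eqref{local}, $\sigma_n$ is bounded in $L^1_{\rm loc}$. For a cutoff $\eta(t,x)$ we thus have $\nabla(\eta u_n)=\Dv(\eta\RR_n)+\tilde\sigma_n$, where $\tilde\sigma_n$ is bounded in $L^1$ and has fixed compact support. In the formula
\[
\eta u_n=\Delta_{t,x}^{-1}\dv\Dv(\eta\RR_n)+\Delta_{t,x}^{-1}\dv\tilde\sigma_n,
\]
the first term tends to $0$ in $L^2$ and the second is relatively compact in $L^1_{\rm loc}$. The function $p_{\beta_0}$ is continuous and strictly increasing. Hence a subsequence of $\rho_n$ converges a.e.\ to some $\rho_*(t,x)$, which is integrable by Fatou's lemma. By \eqref{lsi} we may assume that $g_n\to\rho_*M$ a.e.

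Let $\beta\in\B$ and $\phi\in C_c^\infty(\R^{2d})$. The right-hand side of the renormalised equation, integrated against $\phi$, tends to $0$ in $L^1(0,1)$. If $\nu_n\to0$ this follows from \eqref{local}. If $\theta=1$ it follows from the Cauchy-Schwarz inequality, since this right-hand side equals
\[
\nu_n\nabla_v\cdot\big(\beta'(g_n)g_nw_n\big)-\nu_n\beta''(g_n)g_n\nabla_vg_n\cdot w_n .
\]
Therefore $\iint\beta(g_n)\phi$ converges in $W^{1,1}(0,1)$, hence uniformly, and in the limit
\[
\partial_t\beta(\rho_*M)+v\cdot\Big(\nabla_x\beta(\rho_*M)-\frac F\theta\,\rho_*M\beta'(\rho_*M)\Big)=0 .
\]
By continuity in $v$, this holds in $\mathcal D'_{t,x}$ for every $v$. Take $v=\pm e_i$ and $\beta(s)=T(\log(s/M(e_1)))$ with $T'\in C_c^\infty(\R)$. We obtain
\[
\partial_tT(\log\rho_*)=0,\qquad\theta\nabla_xT(\log\rho_*)=T'(\log\rho_*)F .
\]
So $\rho_*$ does not depend on $t$. The uniform convergence above, for $\beta_0$ and $\beta_0^2$, shows that $\beta_0(g_n(0))\to\beta_0(\rho_*M)$ in $L^2_{\rm loc}$. This gives the convergence of $g_n(0)$.

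Finally take $T=T_k$, equal to the identity on $[-k,k]$, with $0\leq T_k'\leq1$. If $\rho_*\neq0$, the functions $T_k(\log\rho_*)$ are uniformly bounded on a set of positive measure. By Poincar\'e's inequality they are bounded in $W^{1,1}_{\rm loc}$. Hence $\log\rho_*\in L^1_{\rm loc}$, and we conclude by letting $k\to\infty$.
\end{proof}

\begin{coro}\label{relax}
Take $\theta=1$. A solution such that $\int_0^\infty D<\infty$ and $\sup_t\int_t^{t+1}(I+S_+)<\infty$ relaxes.
\end{coro}

\begin{proof}
Let $t_n\to\infty$ and $g_n=f(t_n+\cdot)$. By \eqref{W1} and the bound on $I$, along a subsequence, $\rho_n(t)$ converges narrowly for all $t\in[0,1]$ to one probability measure $\mu$ with finite second moment. Since $\nabla\Gamma$ is locally integrable and vanishes at infinity, $F_n\to-\nabla(V+\chi\Gamma\star\mu)$ in $L^1_{\rm loc}$. So Lemma \ref{comp} applies. The inequality $h\geq0$ reads $\int\rho\log\rho\leq S+K+C$, and $K\leq C(1+D)$. With the bound on $I$, this shows that $\rho_n$ is equi-integrable on $(0,1)\times\R^d$. Hence $\rho_*=\mu$, and $\rho_*M_1$ is an equilibrium. Scheff\'e's lemma gives $f(t_n)\to\rho_*M_1$ in $L^1$.
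\end{proof}

\subsection{A weak type estimate}

\begin{lemm}\label{weak}
Let $u\in L^2(\R_t\times\R^2_x)$ satisfy $\nabla_{t,x}u=\Dv_{t,x}\RR+\sigma_1+\sigma_2$, where $\RR\in L^2$, $\sigma_1\in L^1$, and $\sigma_2$ is a measure of finite total variation $\|\sigma_2\|$. Then
\[
|\{|u|>1/4\}|\leq C\Big(\|\RR\|_2^2+\int\|\sigma_1(t)\|_{L^1_x}^2dt+\|\sigma_2\|^{3/2}\Big)
\]
with an absolute constant $C$.
\end{lemm}

\begin{proof}
Write $z=(t,x)$. Inverting the Laplacian of $\R^3$ gives
\[
|u|\leq|\Delta^{-1}\dv\Dv\RR|+C|z|^{-2}\star|\sigma_1|+C|z|^{-2}\star|\sigma_2| .
\]
The first term is handled by Plancherel's theorem, and the last one by the fact that $|z|^{-2}$ is in weak $L^{3/2}$.

For the middle term, let $a(t)=\|\sigma_1(t)\|_{L^1_x}$ and let $a^*$ be its maximal function. Let $\Omega\subset\R^3$ have finite measure, with time slices $\Omega_t$ of area $\omega(t)$. By rearrangement,
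\[
\sup_{x'}\int_{\Omega_t}\frac{dx}{s^2+|x-x'|^2}\leq\pi\log\Big(1+\frac{\omega(t)}{\pi s^2}\Big).
\]
The right-hand side is a decreasing function of $|s|$, with integral $C\sqrt{\omega(t)}$. Therefore
\[
\int_\Omega|z|^{-2}\star|\sigma_1|\leq C\int\sqrt{\omega(t)}\,a^*(t)\,dt\leq C|\Omega|^{1/2}\|a\|_2 ,
\]
which is the required bound in weak $L^2$.
\end{proof}

\subsection{The logarithmic HLS inequality}

For a probability density $\rho$ on $\R^2$ with finite logarithmic moment, let
\[
\HH(\rho)=\int\rho\log\rho+2\iint\log|x-x'|\,\rho(x)\rho(x')+1+\log\pi .
\]
This quantity is invariant under translations and dilations. We use three known results.
\begin{enumerate}
\item[(a)] $\HH(\rho)\geq0$, with equality exactly for the bubbles $Q_{\lambda,\xi}$ (Carlen and Loss \cite{CL}, Beckner \cite{Bec}).
\item[(b)] $\HH(\rho)\geq\frac18\inf_{\lambda,\xi}\|\rho-Q_{\lambda,\xi}\|_1^2$ (Carlen \cite[Theorem 1.3]{Car}).
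\item[(c)] If $\rho\in L^1(\R^2)$, $\log\rho\in L^1_{\rm loc}$ and $-\Delta\log\rho=8\pi\rho$, then $\log\rho$ is smooth (Brezis and Merle \cite{BM}) and $\rho$ is a bubble (Chen and Li \cite{ChL}).
\end{enumerate}
We need stability in a stronger topology than in (b).

\begin{lemm}\label{stab}
Let $\rho_n\in L^2(\R^2)$ be probability densities with finite second moments. If $\HH(\rho_n)\to0$ and $\|\rho_n-Q_{\lambda_n,\xi_n}\|_1\to0$, then
\[
H(\rho_n|Q_{\lambda_n,\xi_n})\to0,\qquad\iint\log|x-x'|\,\rho_n(x)\rho_n(x')=\log\lambda_n+\frac12+o(1).
\]
\end{lemm}

\begin{proof}
We may assume $\lambda_n=1$ and $\xi_n=0$. The quadratic form
\[
\mathcal E(\phi)=-2\iint\log|x-x'|\,\phi(x)\phi(x')
\]
is nonnegative on functions with zero integral, being a multiple of the squared $\dot H^{-1}$ norm. From $\log|\cdot|\star Q=\frac12\log(1+|x|^2)$ and $\int Q\log(1+|x|^2)=1$ we get
\begin{equation}\label{split}
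\HH(\rho)=H(\rho|Q)-\mathcal E(\rho-Q).
\end{equation}
Write $\rho_n-Q=\eps(q_+-q_-)$, where $\eps=\frac12\|\rho_n-Q\|_1$ and $q_\pm=(\rho_n-Q)_\pm/\eps$ are probability densities. By (a) and \eqref{split} applied to $q_\pm$,
\[
\mathcal E(\rho_n-Q)\leq2\eps^2\big(\mathcal E(q_+-Q)+\mathcal E(q_--Q)\big)\leq2\eps^2\big(H(q_+|Q)+H(q_-|Q)\big).
\]
Since $q_-\leq Q/\eps$, we have $H(q_-|Q)\leq\log(1/\eps)$. With $s=\rho_n/Q-1$, the entropy $H(\rho_n|Q)$ is the integral against $Q$ of the nonnegative function $(1+s)\log(1+s)-s$. As $s\log s\leq(1+s)\log(1+s)$ for $s>0$, it follows that
\[
\eps H(q_+|Q)\leq H(\rho_n|Q)+\eps+\eps\log(1/\eps).
\]
Thus $\mathcal E(\rho_n-Q)\leq2\eps H(\rho_n|Q)+o(1)$, and \eqref{split} shows that $H(\rho_n|Q)$ and $\mathcal E(\rho_n-Q)$ tend to $0$. The function $\log(1+|x|^2)$ has a finite exponential moment under $Q$, so the entropy inequality gives $\int\rho_n\log(1+|x|^2)\to1$. Expanding $\mathcal E(\rho_n-Q)$ gives the second claim.
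\end{proof}

\section{Proof of Theorem \ref{thm1} (case $d=2$)}\label{s4}

\subsection{Subcritical mass}

Let $a=\chi/8\pi<1$ and $\theta=1$. Up to an additive constant,
\[
\F=h+a\HH(\rho)+(1-a)\int\rho\log\rho+P .
\]
We have $\int\rho\log\rho\geq-\eps I-C_\eps$ for every $\eps>0$, and $\F'=-D$. So $\F$ is bounded from below, $D$ is integrable, and $h$, $I$, $\int\rho\log\rho$ are bounded from above. The same then holds for $S=h+\int\rho\log\rho-K-\log2\pi$. Corollary \ref{relax} proves (i).

\subsection{The Lyapunov functional}

In the rest of the section,
\[
\theta=\frac\chi{8\pi}\geq1,\qquad b=1-\frac1\theta\in[0,1).
\]
Then $U=4\theta\log|\cdot|\star\rho$, and \eqref{laws}, \eqref{virial} give
\begin{equation}\label{EG}
G'=2K-2\theta-Y,\qquad(E+G)'=-2\theta b-Y .
\end{equation}
We symmetrise the force term in \eqref{momentum}, as is usual for the Keller-Segel equation \cite{SS}:
\begin{equation}\label{mom2}
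\Big(\frac d{dt}+1\Big)\int\varphi\cdot j=\theta\int\rho\dv\varphi-2\theta\iint\Lambda_\varphi\,\rho\otimes\rho+\int\Pi:\nabla\varphi-\int\rho\,\varphi\cdot\nabla V,
\end{equation}
where
\[
\Lambda_\varphi(x,x')=\frac{(\varphi(x)-\varphi(x'))\cdot(x-x')}{|x-x'|^2},\qquad|\Lambda_\varphi|\leq\|\nabla\varphi\|_\infty .
\]

\begin{prop}\label{lyap}
The functional $\LL=\theta h+\theta\HH(\rho)+P+bG$ satisfies
\begin{equation}\label{L}
\LL'=-\theta D-bY,\qquad\LL\geq h+\theta\HH(\rho)+P\geq0 .
\end{equation}
Moreover $K$ is bounded, $I$, $P$ and $G$ tend to $0$, and
\begin{equation}\label{integ}
\int_0^\infty(D+bI+I^2)\,dt<\infty,\qquad|W(t)|\leq C(1+bt+\sqrt t).
\end{equation}
\end{prop}

\begin{proof}
Up to an additive constant, $\LL=E+\theta S+bG$. Expanding the square in $D$ gives
\[
\iint\frac{|\nabla_vf|^2}f=D+\frac4\theta-\frac{2K}{\theta^2}.
\]
Hence, by \eqref{laws},
\[
(E+\theta S)'=2-2K+2\theta-\theta D-4+\frac{2K}\theta=-\theta D-b(2K-2\theta).
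\]
Adding $bG'$ gives the identity in \eqref{L}. By \eqref{lsi},
\[
\theta h+G\geq\frac12\int\frac{|j+\rho x|^2}\rho\geq0 .
\]
Since $\theta h=h+b\theta h$, the lower bound in \eqref{L} follows.

Thus $h$ and $I$ are bounded, so is $K$ by \eqref{tal}, and $D+bI$ is integrable. It follows that $|2K-2\theta|=\theta|\iint v\cdot w\,f|\leq C\sqrt D$ and $|I'|\leq C\min(1,\sqrt D)$. Multiplying the first identity of \eqref{EG} by $I$, we get
\[
c_0I^2+\Big(\frac{II'}2+\frac{I^2}4\Big)'\leq I(2K-2\theta)+\frac{I'^2}2\leq\frac{c_0}2I^2+CD .
\]
So $I\in L^2(0,\infty)$. As $I$ is Lipschitz, it tends to $0$, and so do $P$ and $G$. Finally $\int_0^tY\leq C\sqrt t$, and the bound on $W$ follows from \eqref{EG}.
\end{proof}

\subsection{Convergence of the Lyapunov functional}

This subsection is devoted to the main step.

\begin{prop}\label{key}
We have $\LL(t)\to0$ as $t\to\infty$.
\end{prop}

We first choose good times. For $r>0$, define the dissipation at scale $r$ by
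\[
D_r(t)=\iint\min\Big(\frac{|x-x'|}r,\frac r{|x-x'|}\Big)\dd(t,x)\rho(t,x')\,dxdx' .
\]
Then $\sum_{r\in2^{\mathbb Z}}D_r\leq4D$. Set
\[
D^*(t)=\sup_{r>0}\frac1r\int_t^{t+r}D,\qquad D^\sharp(t)=\sum_{r\in2^{-\mathbb N}}\frac1r\int_t^{t+r}D_r .
\]
The function $D^\sharp$ is integrable. Fix $\eps>0$. By \eqref{integ}, Markov's inequality and the weak type maximal inequality applied to $D\one_{[T,\infty)}$, the set of $t\in[T,2T]$ where $D^*+D^\sharp+bI+I^2>\eps/T$ has measure $o(T)$. We can therefore choose $t_n\to\infty$ such that
\begin{equation}\label{good}
t_n\,(D^*+D^\sharp+bI+I^2)(t_n)\longrightarrow0 .
\end{equation}
Next choose $\lambda_n>0$ and $\xi_n$ such that
\[
\rho\big(t_n,B(\xi_n,\lambda_n)\big)=\sup_\xi\rho\big(t_n,B(\xi,\lambda_n)\big)=\frac12 .
\]
Since $I\to0$, we have $\lambda_n\to0$ and $\xi_n\to0$. The pairs of points of $B(\xi_n,\lambda_n)$ give $W(t_n)\leq\frac\theta2\log(2\lambda_n)+C$. By \eqref{integ}, $\log(1/\lambda_n)\leq C(bt_n+\sqrt{t_n})$, and so
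\begin{equation}\label{good2}
\kappa_n\log(1/\lambda_n)\longrightarrow0,\qquad\text{where }\kappa_n=D^\sharp(t_n)+I(t_n).
\end{equation}
Define
\[
f_n(\tau,y,v)=\lambda_n^2f(t_n+\lambda_n\tau,\xi_n+\lambda_ny,v),\qquad\tau\in[0,1].
\]
This function solves \eqref{eqg} with $\nu_n=\lambda_n$ and
\[
F_n=-\lambda_n\nabla V(\xi_n+\lambda_ny)-4\theta\frac y{|y|^2}\star\rho_n .
\]
Its dissipation satisfies $\int_0^1D_n\,d\tau\leq D^*(t_n)$. Below, $n$ is large and we pass to subsequences freely.

\step{Step 1: all the mass lives at the scale $\lambda_n$.}
Let $\mu$ be a vague limit of $\rho_n(0)$. By \eqref{W1}, it is also the limit of $\rho_n(\tau)$ for all $\tau\in[0,1]$. By the choice of $\lambda_n$, we have $\mu(\R^2)\geq1/2$, and the atoms of $\mu$ have mass at most $1/2$.

Fix $y_0\in\R^2$, $R>0$ and $N\geq4$, and let $\varphi(y)=(y-y_0)\zeta((y-y_0)/R)$. Write \eqref{mom2} in the rescaled variables, and integrate it against the weight $\eta(\tau)=6\tau(1-\tau)$. The terms containing $j$ and $\Pi$ vanish in the limit by \eqref{local}, and so does the term containing $V$. Hence
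\[
\int_0^1\eta(\tau)\Big(\int\rho_n\dv\varphi-2\iint\Lambda_\varphi\,\rho_n\otimes\rho_n\Big)d\tau\longrightarrow0 .
\]
The field $\varphi$ is Lipschitz uniformly in $R$. On $B(y_0,R)$ we have $\dv\varphi=2$, and $\Lambda_\varphi=1$ when both points lie in this ball. Moreover $|\Lambda_\varphi|\leq C/N$ when one point lies outside $B(y_0,NR)$. Therefore, for all but countably many $R$,
\[
\big|\mu(B(y_0,R))-\mu(B(y_0,R))^2\big|\leq C\mu\{R\leq|y-y_0|\leq NR\}+\frac CN .
\]
Let $R\to0$ or $R\to\infty$, and then $N\to\infty$. We find that $\mu(\{y_0\})$ and $\mu(\R^2)$ belong to $\{0,1\}$. So $\mu$ is a probability measure without atoms, and $\rho_n(\tau)\to\mu$ narrowly, uniformly in $\tau$. In particular, for each $m\in(0,1)$ there is $r_m>0$ such that for large $n$
\begin{equation}\label{noatom}
\sup_{\tau\in[0,1]}\sup_y\rho_n\big(\tau,B(y,r_m)\big)\leq m .
\end{equation}

\step{Step 2: no entropy is carried by high densities.}
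We claim that
\begin{equation}\label{inner}
\lim_{L\to\infty}\limsup_{n\to\infty}\int_0^1\!\!\int\rho_n\log_+(\rho_n/L)\,dyd\tau=0 .
\end{equation}
For an integer $k\geq0$, let $L=2^k$ and let $\pi_k$ be the projection of $\R$ onto $[\sqrt{L/2},\sqrt{2L}]$. Put
\[
N_k=L\,|\{(\tau,y):\rho_n>L\}|,\qquad e_k=\int_0^1\!\!\iint\big|\pi_k(\sqrt{f_n})-\pi_k(\sqrt{\rho_nM})\big|^2 .
\]
Almost every point belongs to at most two of these intervals, so $\sum_k|\pi_k(s)-\pi_k(s')|^2\leq2|s-s'|^2$. By \eqref{lsi},
\begin{equation}\label{sume}
\sum_ke_k\leq\theta D^*(t_n).
\end{equation}
Let $a(\tau,y)=|\{v\in B_2:f_n>L\}|$, so that $a\leq\min(4\pi,\rho_n/L)$. If $\rho_n\leq L$ and $f_n>L$, then $\rho_nM\leq L/2$, and the integrand of $e_k$ is at least $cL$. Hence
\begin{equation}\label{abound}
L\|a\|_{L^1_{\tau,y}}\leq4\pi N_k+Ce_k .
\end{equation}

Apply Lemma \ref{ell} with $\beta(s)=\beta_1(s/L)$, where $\beta_1$ is smooth, nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Extend all functions by zero for $\tau\notin[0,1]$. Since $|\beta(s^2)-\beta(s'^2)|\leq CL^{-1/2}|\pi_k(s)-\pi_k(s')|$,
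\begin{equation}\label{Rbound}
\|\RR\|_2^2+\|u-p_\beta(\rho_n)\|_2^2\leq Ce_k/L .
\end{equation}
The boundary measures have mass at most $C/L$, and
\[
|\sigma|\leq C(1+|F_n|)\,a+\frac CL\int\frac{|\nabla_vf_n|^2}{f_n}dv .
\]
In the gravitational part of $F_n$ we use
\[
\frac1{|y|}\leq\frac1{r_m}+\int_0^{r_m}\one_{|y|<r}\frac{dr}{r^2}.
\]
This splits the source, boundary measures included, as $\sigma_1+\sigma_2$, where $\sigma_1$ corresponds to the last integral. By \eqref{local}, the bound $a\leq\rho_n/L$ and the boundedness of $\int|\nabla V|\rho$, we have $\|\sigma_2\|\leq C_m/L$. By \eqref{noatom} and the bound $a\leq4\pi$,
\[
\|\sigma_1(\tau)\|_{L^1_y}\leq C\int_0^{r_m}\min\big(r^2,m\|a(\tau)\|_{L^1_y}\big)\frac{dr}{r^2}\leq C\big(m\|a(\tau)\|_{L^1_y}\big)^{1/2}.
\]

Fix an integer $l$ such that $2^lM\geq2$ on $B_1$. Where $\rho_n>2^lL$ we have $p_\beta(\rho_n)\geq\pi/4$, so that either $u>1/4$ or $|u-p_\beta(\rho_n)|>1/4$. Lemma \ref{weak}, \eqref{abound} and \eqref{Rbound} give
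\[
N_{k+l}\leq C_1mN_k+Ce_k+C_m2^{-k/2},
\]
where $C_1$ depends only on $\theta$. Fix $m$ with $C_1m\leq1/2$. The tails $\Sigma_k=\sum_{i\geq k}N_i$ are at most $2$, and by \eqref{sume} they satisfy
\[
\Sigma_{k+l}\leq\tfrac12\Sigma_k+CD^*(t_n)+C2^{-k/2}.
\]
By iteration, for some $\gamma>0$,
\[
\int_0^1\!\!\int\rho_n\one_{\rho_n>2^k}\leq2\Sigma_k\leq C\big(2^{-\gamma k}+D^*(t_n)\big).
\]
We use this bound for $k\leq4t_n$. For $k>4t_n$ we bound the same integral by $C2^{-k}e^{2t_n}$, which follows from \eqref{interp} and $\|f_n\|_\infty\leq Ce^{2t_n}$. Summing over $k\geq k_0$, we obtain
\[
\int_0^1\!\!\int\rho_n\log_+(\rho_n/2^{k_0})\leq C\big(2^{-\gamma k_0}+t_nD^*(t_n)+2^{-4t_n}e^{2t_n}\big).
\]
Now \eqref{inner} follows from \eqref{good}.

\step{Step 3: no energy is carried by large distances.}
We claim that
\begin{equation}\label{outer}
\lim_{R\to\infty}\limsup_{n\to\infty}\sup_{\tau\in[0,1]}\int\rho_n(\tau,y)\log_+(|y|/R)\,dy=0 .
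\end{equation}
By \eqref{W1} it is enough to consider $\tau=0$. We return to the original variables and write $z=x-\xi_n$.

Let $A\geq8$ be a power of $2$, to be fixed later. By Step 1, there is $R_A$ such that $\rho(t_n)\{|z|>r/2A^2\}\leq1/2A$ for $r\geq R_A\lambda_n$ and $n$ large. By \eqref{W1}, $\mathcal W_1(\rho(t),\rho(t_n))\leq\theta r\sqrt{D^*(t_n)}$ for $t\in J_r=[t_n,t_n+r]$. Hence, for large $n$,
\begin{equation}\label{core}
\rho(t)\{|z|>r/A^2\}\leq1/A\qquad\text{for all }r\geq R_A\lambda_n\text{ and }t\in J_r .
\end{equation}
Fix a dyadic $r\in[R_A\lambda_n,1/A]$. We call $\{|z|\leq r/A^2\}$ the core, and we consider the nested annuli
\begin{align*}
\Omega_0&=\{r/2<|z|\leq r\},&\Omega_1&=\{r/4\leq|z|\leq3r/2\},\\
\Omega_2&=\{r/A\leq|z|\leq2r\},&\Omega_3&=\{r/2A<|z|\leq4r\}.
\end{align*}
Restricting $x'$ to the core in the definition of $D_r$, we get $\int_{\Omega_3}\dd\leq8AD_r$ on $J_r$. Put $\overline D_r=r^{-1}\int_{J_r}D_r$. For a Lipschitz cutoff $\psi$, the continuity equation and \eqref{local} give
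\[
\Big|\frac d{dt}\Big(\int\psi^2\rho\Big)^{1/2}\Big|\leq\theta\Big(\int|\nabla\psi|^2\dd\Big)^{1/2}.
\]
With cutoffs adapted to the annuli, we deduce that for $t\in J_r$
\begin{equation}\label{transp}
\rho(t_n,\Omega_0)\leq2\rho(t,\Omega_1)+C_A\overline D_r,\qquad\rho(t,\Omega_2)\leq2\rho(t_n,\Omega_3)+C_A\overline D_r .
\end{equation}

Now use \eqref{mom2} with $\varphi=z\,q(s)$ and $s=|z|/r$, where $q$ vanishes outside $[1/A,2]$ and
\[
q(s)=2\Big(s-\frac1A\Big)\text{ on }\Big[\frac1A,\frac2A\Big],\qquad q(s)=s\text{ on }\Big[\frac2A,\frac32\Big],\qquad q(s)=3(2-s)\text{ on }\Big[\frac32,2\Big].
\]
This field is supported in $\Omega_2$, it satisfies $|\varphi|\leq3r$, and its Lipschitz constant is bounded independently of $A$ and $r$. If $x\in\Omega_2$ and $x'$ is in the core, then $\Lambda_\varphi(x,x')=q(s)+O(1/A)$. By \eqref{core}, the pairs with one point in $\Omega_2$ and the other outside the core have measure at most $2\rho(t,\Omega_2)/A$. Since $\dv\varphi=2q+sq'$,
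\[
\int\rho\dv\varphi-2\iint\Lambda_\varphi\,\rho\otimes\rho=-\int(2q-sq')\rho+O\Big(\frac{\rho(t,\Omega_2)}A\Big).
\]
Moreover $2q-sq'\geq\frac14\one_{\Omega_1}-\frac2A\one_{\Omega_2}$. The term of \eqref{mom2} containing $V$ is $O(r\rho(t,\Omega_2))$, and $r\leq1/A$.

Integrate \eqref{mom2} over $J_r$ against $r^{-1}\eta((t-t_n)/r)$, and move the time derivative onto the weight. By \eqref{local} and Young's inequality, the terms containing $j$ and $\Pi$ are at most
\[
\frac Cr\int_{J_r}\int_{\Omega_2}\big(\sqrt{\rho\,\dd}+\dd\big)\leq\frac CA\sup_{t\in J_r}\rho(t,\Omega_2)+C_A\overline D_r .
\]
So the weighted time average of $\rho(t,\Omega_1)$ is bounded by an expression of the same form. With \eqref{transp} we arrive at
\begin{equation}\label{annulus}
\rho(t_n,\Omega_0)\leq\frac{C_2}A\rho(t_n,\Omega_3)+C_A\overline D_r,
\end{equation}
where $C_2$ does not depend on $A$.

Fix $A$ such that $C_2\log_2(8A)\leq A/2$. Let $\Phi(r)=\rho(t_n)\{|z|>r\}$. Since $\xi_n\to0$, we have $\Phi(r)\leq4I(t_n)/r^2$ for $r\geq1/A$. Sum \eqref{annulus} over the dyadic radii in $[2r,1/A]$. The corresponding annuli $\Omega_3$ lie in $\{|z|>r/A\}$ and overlap at most $\log_2(8A)$ times. Hence
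\[
\Phi(r)\leq\tfrac12\Phi(r/A)+C\kappa_n\qquad\text{for dyadic }r\in[R_A\lambda_n,1/A].
\]
By iteration, there is $\gamma>0$ such that $\Phi(r)\leq C(\lambda_n/r)^\gamma+C\kappa_n$ for all $r\leq1/A$. Therefore, for $R\geq1$,
\[
\int\rho_n(0,y)\log_+(|y|/R)\,dy=\int_{R\lambda_n}^\infty\Phi(r)\frac{dr}r\leq CR^{-\gamma}+C\kappa_n\log(1/\lambda_n),
\]
and \eqref{outer} follows from \eqref{good2}.

\step{Step 4: identification of the limit.}
By Step 1, $F_n\to-4\theta\frac y{|y|^2}\star\mu$ in $L^1_{\rm loc}$, so Lemma \ref{comp} applies. By tightness and \eqref{inner}, $\rho_n\to\rho_*$ in $L^1((0,1)\times\R^2)$, and $\rho_*=\mu$. Taking the divergence of $\theta\nabla\log\rho_*=F$ gives $-\Delta\log\rho_*=8\pi\rho_*$. By (c), $\rho_*$ is a bubble.

We now pass to the limit in $\HH$. The integral of $\rho_n\log_+\rho_n$ converges by \eqref{inner}. The integral of $\log_+|y-y'|\,\rho_n\otimes\rho_n$ converges by \eqref{outer}, because
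\[
\log_+\frac{|y-y'|}{2R}\leq\log_+\frac{|y|}R+\log_+\frac{|y'|}R .
\]
Fatou's lemma applies to the two negative parts. Therefore
\[
\limsup_{n\to\infty}\int_0^1\HH(\rho_n(\tau))\,d\tau\leq\HH(\rho_*)=0 .
\]
Recall that $\HH$ is scale invariant, that $h\leq\theta D/2$, and that $P$ and $G$ tend to $0$. Thus $\int_0^1\LL(t_n+\lambda_n\tau)d\tau\to0$. Since $\LL$ is nonnegative and nonincreasing, Proposition \ref{key} is proved. \qed

\subsection{The profile and the supercritical rate}

By Proposition \ref{key} and \eqref{L}, $h(t)\to0$ and $\HH(\rho(t))\to0$. By \eqref{tal}, $K\to\theta$. By (b) and Lemma \ref{stab}, there are $\tilde\lambda(t)$ and $\xi(t)$ such that
\[
H(\rho(t)|Q_{\tilde\lambda(t),\xi(t)})\to0,\qquad W(t)=2\theta\log\tilde\lambda(t)+\theta+o(1).
\]
Since $I\to0$, both $\tilde\lambda$ and $\xi$ tend to $0$. Define
\[
\lambda(t)=\exp\Big(\frac{E(t)+G(t)}{2\theta}-1\Big).
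\]
Then $\lambda/\tilde\lambda\to1$, so $\log(Q_{\lambda,\xi}/Q_{\tilde\lambda,\xi})\to0$ uniformly on $\R^2$. Hence
\[
H(f|Q_{\lambda,\xi}M_\theta)=h+H(\rho|Q_{\lambda,\xi})\longrightarrow0,
\]
which proves (ii). By \eqref{EG}, the scale obeys the exact equation
\begin{equation}\label{ode}
\frac{\lambda'}\lambda=-b-\frac Y{2\theta}.
\end{equation}
If $b>0$, then $Y$ is integrable by \eqref{integ}, and (iii) follows.

\subsection{The critical rate}

Let $\theta=1$ and $b=0$. The bubble has infinite variance. By \eqref{profile} and Fatou's lemma,
\[
\frac I{\lambda^2}\geq\frac1{2\lambda^2}\iint|x-x'|^2\rho\otimes\rho\longrightarrow\infty .
\]
By \eqref{ode}, $(\lambda^{-2})'=Y/\lambda^2\to\infty$, and so $t^{1/2}\lambda(t)\to0$.

For the lower bound, fix $\alpha\in(1,2)$. The centre of mass $X=\int x\rho$ satisfies $X\to0$ and $|X'|\leq\sqrt D$. Put
\[
z=x-X(t),\qquad q=\min(|z|,1)^\alpha,\qquad\varphi=qz,\qquad Z=\int q\,(1+|z|^2)\rho .
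\]
The quantity $Z$ dominates both $\int|z|^\alpha\rho$ and $\int|z|^2\rho$. We have $|\nabla\varphi|\leq Cq$ and $\dv\varphi\leq(2+\alpha)q$. Also $\Lambda_\varphi\geq0$, since $\varphi$ is the gradient of a convex function.

We use \eqref{mom2} with this field. Its time dependence adds a term bounded by $C|X'|\int|j|\leq CD$. By \eqref{local} and Assumption \ref{A1},
\[
\Big|\int\varphi\cdot j\Big|+\Big|\int\Pi:\nabla\varphi\Big|\leq C(\sqrt{ZD}+D),\qquad z\cdot\nabla V(x)\geq\frac{c_0}2|z|^2-C|X|^2 .
\]
Fix $\eps>0$ such that $4(1-3\eps)>2+\alpha$, and let $\ell(t)$ be any radius such that $\rho\{|z|\leq\ell\}\geq1-\eps$. If $|z'|\leq\ell$ and $|z|\geq\ell/\eps$, then $\Lambda_\varphi(x,x')\geq(1-2\eps)q(z)$. Keeping only these pairs and the symmetric ones, we get
\[
2\iint\Lambda_\varphi\,\rho\otimes\rho\geq4(1-3\eps)\Big(\int q\rho-(\ell/\eps)^\alpha\Big).
\]
Since $X\to0$, these bounds give for large $t$
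\begin{equation}\label{critvir}
\frac d{dt}\int\varphi\cdot j\leq-cZ+C(\ell^\alpha+D).
\end{equation}

We now choose $\ell$. Let $\eps'\leq\eps$. By \eqref{profile} there is $R$ such that $B=B(\xi,R\lambda)$ has mass at least $1-\eps'$ for large $t$. We may thus take $\ell=R\lambda+|X-\xi|$. The identity
\[
\rho(B)(X-\xi)=\int_B(x-\xi)\rho+\int_{B^c}z\rho
\]
and H\"older's inequality give $\ell^\alpha\leq C(R\lambda)^\alpha+C\eps'^{\,\alpha-1}Z$. We fix $\eps'$ so small that the last term is absorbed in \eqref{critvir}.

To control $X$, note that $X''+X'=-\int\rho\nabla V$. Hence
\[
\Big(X\cdot X'+\frac{|X|^2}2\Big)'\leq D-\frac{c_0}2|X|^2+CZ .
\]
We integrate this inequality and \eqref{critvir}. The boundary terms are bounded, $D$ is integrable, and $Y\leq CI\leq C(|X|^2+Z)$. So there is $T_0$ such that, for $T_0\leq s\leq t$,
\[
\log\frac{\lambda(s)}{\lambda(t)}=\frac12\int_s^tY\leq C+C\int_s^t\lambda^\alpha .
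\]
Suppose that $t$ is large and $\lambda(t)<t^{-1/\alpha}$. Choose $s\in[T_0,t]$ with $\lambda(s)=t^{-1/\alpha}$. As $\lambda$ is decreasing, the last integral is at most $1$. Thus $\lambda(t)\geq ct^{-1/\alpha}$ for all large $t$. Since $\alpha<2$ is arbitrary, (iv) follows, and the proof of Theorem \ref{thm1} is complete. \qed

\section{Proof of Theorem \ref{thm2} (case $d=3$)}\label{s5}

\subsection{A monotonicity formula}

In this section $\theta=1$. Expanding the square in \eqref{defA} gives
\begin{equation}\label{A}
\A=E+I'+3I+\frac32 .
\end{equation}
By \eqref{virial}, $K=G'-E+P+Y$. Hence $E'=3-2K=3-I''-I'+2E-2(P+Y)$, that is,
\begin{equation}\label{Ap}
\A'=2\A-6I-2(P+Y).
\end{equation}
In particular $e^{-2t}\A$ is strictly decreasing.

\subsection{The collapsing case}

Assume that $\A(f(t_0))\leq0$ for some $t_0$. Then $-W\geq-\A\geq ce^{2t}$ for $t\geq t_0+1$. On the other hand, \eqref{W3} and $\|f(t)\|_\infty\leq Ce^{3t}$ give $|W|\leq Ce^t\sqrt K$. As $E'\leq3$, we have
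\[
K\leq E(0)+3t+Ce^t\sqrt K,
\]
so that $K\leq Ce^{2t}$. Together, these inequalities show that $K$ and $|W|$ are both comparable to $e^{2t}$.

Let $\tilde\rho(y)=e^{-6t}\rho(t,e^{-2t}y)$. By \eqref{interp} and the bounds just obtained,
\[
\|\tilde\rho\|_{5/3}\leq C,\qquad\iint\frac{\tilde\rho(y)\tilde\rho(y')}{|y-y'|}\geq c .
\]
H\"older's inequality gives $\tilde\rho(B(y,r))\leq Cr^{6/5}$. Splitting the double integral at $|y-y'|=\eps$ and $|y-y'|=R$, we also get
\[
c\leq C\eps^{1/5}+\frac1\eps\sup_y\tilde\rho(B(y,R))+\frac1R .
\]
Choosing $\eps$ small and $R$ large bounds the supremum from below, uniformly in time. This proves (ii).

\subsection{The relaxing case}

Assume now that $\A>0$ for all times.

\step{Step 1: the free energy is bounded from below.}
Integrating \eqref{Ap} gives $\int_0^T\A\geq3\int_0^TI-\A(f_0)/2$. By \eqref{A} and \eqref{Ap},
\[
E-P-Y=\Big(\frac\A2-I\Big)'-\frac32 .
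\]
It follows that, for all $T\geq0$,
\begin{equation}\label{cesaro}
\int_0^T(T-t)(E-P-Y)\,dt\geq-C(1+T^2).
\end{equation}
Let $T\geq1$. One more integration gives $\int_0^T(T-t)^2(E-P-Y)dt\geq-CT^3$. Since $2K=3-E'$ and $P+Y\geq0$, \eqref{cesaro} also gives
\[
2\int_0^T(T-t)^2K\,dt=T^3+T^2E(0)-2\int_0^T(T-t)E\,dt\leq CT^3 .
\]
By Gibbs' inequality $S+K+P\geq-C$, so that $\F\geq(E-P-Y)-K-C$. Therefore $\int_0^T(T-t)^2\F\,dt\geq-CT^3$. As $\F$ is nonincreasing, it is bounded from below, and $\int_0^\infty D<\infty$.

\step{Step 2: bounds on the moment of inertia and the entropy.}
By \eqref{local}, $|I'|\leq2\sqrt{ID}$. Hence $|\sqrt{I(s)}-\sqrt{I(t)}|\leq C\sqrt{|s-t|}$, and so $I(s)\geq(1-\eps)I(t)-C_\eps|s-t|$ for every $\eps>0$. From \eqref{Ap} and the positivity of $\A$,
\[
\A(f(t))\geq(6+2c_0)\int_t^\infty e^{-2(s-t)}I(s)\,ds\geq\Big(3+\frac{c_0}2\Big)I(t)-C .
\]
By \eqref{A}, this implies
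\[
E\geq\frac{c_0}2I-|I'|-C\geq\frac{c_0}4I-C(1+D).
\]
Moreover $S\geq-K-\frac{c_0}8I-C$ and $K\leq C(1+D)$. Since $E+S\leq\F(0)$, we obtain $I+S_+\leq C(1+D)$. Corollary \ref{relax} now proves (i).

\step{Step 3: the mass cannot be large.}
By Step 2, the averages and the oscillations of $\sqrt I$ on unit intervals are bounded, so $I$ is bounded. Since $D$ is integrable, $G$ is bounded along some sequence $T_n\to\infty$. By \eqref{local}, $|2K-3|\leq C(\sqrt D+D)$. Averaging \eqref{virial} over $[0,T_n]$, we get
\[
\frac1{T_n}\int_0^{T_n}(Y-W)\,dt\longrightarrow3 .
\]
On the other hand $\iint|x-x'|^2\rho\otimes\rho\leq2I$. By Jensen's inequality and the arithmetic-geometric mean inequality,
\[
Y-W\geq c_0I+\frac\chi{8\pi\sqrt{2I}}\geq3\Big(\frac{c_0\chi^2}{512\pi^2}\Big)^{1/3}.
\]
Hence $\chi\leq16\pi\sqrt{2/c_0}$ whenever $\A$ stays positive. This proves (iii) and completes the proof of Theorem \ref{thm2}. \qed

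\end{document}
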